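# Counterexamples to the strict spinorial Yamabe inequality in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bär–Hijazi–Lott invariant of a closed spin manifold is at most that of the round sphere. A basic open question in the spinorial Yamabe problem asks whether the inequality is strict for all other conformal classes, as it is in the theorem of Aubin and Schoen. We show that the answer is no in every dimension $n\ge2$. Equality holds, and the invariant is not attained, on explicit nearly round ellipsoids ($n\ge3$) and on long products $S^1\times S^{n-1}$ ($n\ge2$). For $n\ge5$ this happens on an open set of metrics on $S^n$. The dimension five is sharp.

## 1. Introduction

Let $(M^n,g,\sigma)$ be a closed connected spin manifold with Dirac operator $D$. Put
$$p=\frac{2n}{n-1},\qquad q=\frac{2n}{n+1},\qquad \omega=\operatorname{vol}(S^n),\qquad \Lambda=\frac n2\,\omega^{1/n}.$$

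Gong and Lu [GL] solve coupled nonlinear Dirac systems with subcritical exponents. At the conformally invariant exponent, their system reduces on the diagonal to the spinorial Yamabe equation
$$D\psi=|\psi|^{2/(n-1)}\psi. \tag{1.1}$$
The variational problem for (1.1) is compact below the level $\int|\psi|^p=\Lambda^n$ [I1]. Whether there is a nonzero solution below this level is decided by the Bär–Hijazi–Lott invariant $\lambda^+_{\min}$, where
$$\lambda^\pm_{\min}=\inf_{\tilde g\in[g]}|\lambda_1^\pm(\tilde g)|\operatorname{vol}(M,\tilde g)^{1/n}$$
and $\lambda_1^\pm$ are the first positive and negative eigenvalues. We write $\lambda_{\min}=\min(\lambda^+_{\min},\lambda^-_{\min})$.

One always has $\lambda^\pm_{\min}\le\Lambda$ [A1, AGHM], with equality on the round sphere [H, B1]. Ammann [A2] proved that if $\lambda^+_{\min}<\Lambda$, then the infimum is attained by a generalized metric and (1.1) has a nonzero solution. By Hijazi's inequality [H], this strict inequality also implies the Aubin–Schoen inequality for the Yamabe constant when $n\ge3$. This leads to the following question.

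> **Problem.** Is $\lambda^+_{\min}<\Lambda$, or at least $\lambda_{\min}<\Lambda$, whenever $(M,g)$ is not conformal to the round sphere?

**Previous results.** Ammann, Humbert and Morel [AHM] proved $\lambda_{\min}<\Lambda$ when $D$ is invertible and $g$ is conformally flat near a point with nonzero mass endomorphism. Nonvanishing of the mass was proved for generic metrics that are flat near a point, under suitable hypotheses, in [ADHH]. Further examples with strict inequality are given in [IX, WX].

The preprint [SX] claimed the strict inequality for all metrics that are not locally conformally flat in dimensions $n\ge6$, and hence for a dense set of metrics. Wei and Xu [WX] recently acknowledged a gap in that proof. They found that the Weyl term in the energy of a concentrating bubble contains a Clifford four-form and can have the unfavourable sign. This does not exclude other test spinors, and they state the Problem as open.

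**New results.** We say that $(M,g,\sigma)$ *satisfies $(*)$* if $D$ is invertible and
$$\Big|\int_M\langle D^{-1}\phi,\phi\rangle\Big|<\Lambda^{-1}\|\phi\|_q^2\qquad\text{for all }\phi\in L^q\setminus\{0\}. \tag{$*$}$$

Suppose $(*)$ holds and $D\psi=\pm V\psi$ with $0\le V\in L^n$ and $0\neq\psi\in L^p$. Take $\phi=V\psi$. Since $\|\phi\|_q^2\le\|V\|_n\int V|\psi|^2$, we get $\|V\|_n>\Lambda$. Hence $(*)$ has the following consequences:

- $\lambda^+_{\min}=\lambda^-_{\min}=\Lambda$;
- neither infimum is attained, even by a generalized metric $V^2g$ with $V\in L^n$;
- every nonzero solution of (1.1) has $\int|\psi|^p>\Lambda^n$.

**Theorem 1.** *Let $n\ge3$ and $Q(x)=x_1^2+x_2^2-x_3^2-x_4^2$. For all sufficiently small $s\ne0$, the ellipsoid*
$$\mathcal E_s=\{x\in\mathbb R^{n+1}:|x|^2+sQ(x)=1\}$$
*is not locally conformally flat and satisfies $(*)$. If $n\ge5$, the same is true of every smooth metric in a $C^{10}$-neighbourhood of the metric of $\mathcal E_s$.*

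**Theorem 2.** *Let $n\ge2$. Give $M_T=(\mathbb R/T\mathbb Z)\times S^{n-1}$ the product metric and the product of the bounding spin structures. Then $M_T$ satisfies $(*)$ for all sufficiently large $T$.*

Thus the spinorial analogues of both Aubin's theorem and Schoen's theorem are false, even under positive scalar curvature. Theorem 1 also shows that the two statements of [SX] mentioned above cannot be repaired. The next result shows that the condition $n\ge5$ in Theorem 1 is sharp.

**Theorem 3.** *Let $M$ be a closed connected spin manifold of dimension $3$ or $4$. Among smooth metrics with invertible Dirac operator, those with $\lambda_{\min}<\Lambda$ form a $C^1$-open and $C^\infty$-dense set.*

Invertibility is generic on $S^3$ and $S^4$ [M]. So, for $n\ge3$, the strict inequality $\lambda_{\min}<\Lambda$ is generic on $S^n$ exactly when $n\le4$. We make no claim about solutions of (1.1) of higher energy.

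**Method.** To prove $(*)$ we must control all spinors, at all concentration scales. For Theorem 1 we attach to each point and scale a gauge in which the metric is transverse-traceless to first order. In that gauge the Killing spinors remain eigenspinors to first order. The second-order term is a positive trace term plus a four-form, and the symmetries of the ellipsoid kill the four-form at every point and scale. A degree argument selects the gauge suited to a given spinor, and a stability inequality controls the remainder. The use of a gauge adapted to the bubble is inspired by Brendle [Br].

## 2. Preliminaries

We write $\langle\cdot,\cdot\rangle$ for the real part of the Hermitian product and $(\cdot,\cdot)$ for its integral. Our convention is $X\cdot X\cdot=-|X|^2$. Vectors act skew-symmetrically on spinors, and three-forms act symmetrically.

Under a conformal change $g\mapsto u^2g$, we transform $\psi\in L^p$ to $u^{-(n-1)/2}\psi$ and $\phi\in L^q$ to $u^{-(n+1)/2}\phi$. This preserves the equation $D\psi=\phi$, the pairing $(\psi,\phi)$, and the measures $|\psi|^pdv$ and $|\phi|^qdv$. In particular, $(*)$ is conformally invariant.

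A reflection of $S^n$, or of the factor $S^{n-1}$ of $M_T$, changes the sign of $D$. The families of metrics in Theorems 1 and 2 can be taken invariant under such a reflection. **It therefore suffices to prove $(*)$ without the absolute value.**

### 2.1 Changing the metric

Let $b$ be a positive $g$-symmetric endomorphism field with $\det b=1$. The metric $g_b=g(b^{-1}\cdot,b^{-1}\cdot)$ has the same volume form as $g$. Identify the spinor bundles through the map of orthonormal frames $e_i\mapsto be_i$, as in [BG]. The Dirac operator of $g_b$ becomes
$$D_b=\sum_ie_i\cdot\nabla_{be_i}+\tfrac12\operatorname{div}b+\Theta_b,\qquad
\Theta_b=\frac14\sum_{i,j,l\text{ distinct}}g\big((b^{-1}-1)(\nabla_{be_i}b)e_j,e_l\big)\,e_ie_je_l. \tag{2.1}$$

To see this, compute at a point where $\nabla e_i=0$. The zeroth-order term is a vector plus a three-form. Symmetry of $D_b$ forces the vector to be $\frac12\operatorname{div}b$. The three-form is $\frac18\sum g_b([be_i,be_j],be_l)e_ie_je_l$, summed over distinct indices. This is the stated expression with $b^{-1}$ in place of $b^{-1}-1$, and the two agree because $\nabla_Xb$ is symmetric.

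### 2.2 Stability on the round sphere

Let $g_0$ be the round metric, $D_0$ its Dirac operator, and $G_0=D_0^{-1}$. The first positive eigenspace $\mathcal K=\ker(D_0-\frac n2)$ consists of the Killing spinors, $\nabla_X\xi=-\frac12X\cdot\xi$. They have constant length. Let $\mathcal K_1$ be the set of those with $|\xi|\equiv1$.

We use the sharp inequality
$$(G_0\phi,\phi)\le\Lambda^{-1}\|\phi\|_q^2, \tag{2.2}$$
in which equality holds exactly for Möbius images of elements of $\mathcal K$ (see [H, B1, A2, BMW, WZ]).

Call $\phi$ *normalized* if $\|\phi\|_q^q=\omega$, and *balanced* if $\int_{S^n}y\,|\phi|^q=0$ in $\mathbb R^{n+1}$. By Hersch's lemma, every normalized $\phi$ has a balanced Möbius image. For normalized $\phi$, and for any $r\in L^q$, set
$$\delta(\phi)=\tfrac2n\omega-(G_0\phi,\phi)\ge0,\qquad \mathcal N(r)=\int_{S^n}\min(|r|^2,|r|^q).$$

The next lemma is a version of the stability theorem of Wang and Zhang [WZ], with a stronger remainder of the kind used by Figalli and Zhang [FZ]. Its last step is a form of Isobe's nondegeneracy theorem [I2].

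**Lemma 4.** *There is $c>0$ such that every normalized balanced $\phi$ satisfies $\delta(\phi)\ge c\,\mathcal N(\phi-\xi)$ for some $\xi\in\mathcal K_1$.*

*Proof.* Otherwise there are normalized balanced $\phi_k$ with $\delta(\phi_k)<k^{-1}\min_{\xi\in\mathcal K_1}\mathcal N(\phi_k-\xi)$. Then $\delta(\phi_k)\to0$. We pass to subsequences freely.

*Compactness.* Let $\phi_k\rightharpoonup\phi$ in $L^q$ and $|\phi_k|^qdv\rightharpoonup\nu$. Then $\psi_k=G_0\phi_k\rightharpoonup\psi=G_0\phi$ in $W^{1,q}$. By Lions' lemma [L], the weak limit of $|\psi_k-\psi|^pdv$ is purely atomic. Hölder's inequality then gives
$$\langle\phi_k,\psi_k\rangle dv\rightharpoonup\langle\phi,\psi\rangle dv+\sum_j\tau_j\delta_{x_j}.$$
Apply (2.2) to $D_0(\zeta\psi_k)$, let $k\to\infty$, and shrink the cutoff $\zeta$ to $x_j$. This gives $\tau_j\le\Lambda^{-1}\nu(\{x_j\})^{2/q}$. Hence
$$\omega^{2/q}\le\|\phi\|_q^2+\sum_j\nu(\{x_j\})^{2/q},\qquad \|\phi\|_q^q+\sum_j\nu(\{x_j\})\le\omega.$$
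Since $2/q>1$, a single term carries all the mass. It is not an atom, because $\nu$ is balanced. So $\phi_k\to\phi$ strongly, and $\phi$ is a balanced optimizer.

The density $|\phi|^q$ of an optimizer is a multiple of $|y+z|^{-2n}$ with $|z|<1$. This is balanced only for $z=0$. Thus $\phi=\xi\in\mathcal K_1$.

*Linearization.* Let $\xi_k\in\mathcal K_1$ be the normalized orthogonal projection of $\phi_k$ to $\mathcal K$. Put $r_k=\phi_k-\xi_k$, $s_k=\mathcal N(r_k)^{1/2}\to0$ and $v_k=r_k/s_k$. The function
$$B_k=|\xi_k+r_k|^q-1-q\langle\xi_k,r_k\rangle$$
is comparable to $\min(|r_k|^2,|r_k|^q)$. Where $r_k$ is small,
$$\tfrac2qB_k=|r_k|^2-\tfrac2{n+1}\langle\xi_k,r_k\rangle^2+O(|r_k|^3).$$
For every affine function $\ell$ of $y$, the constraints give $q\int\ell\langle\xi_k,r_k\rangle=-\int\ell B_k=O(s_k^2)$. Taking $\ell=1$, we find
$$\tfrac2q\int B_k-\tfrac n2(G_0r_k,r_k)=\tfrac n2\delta(\phi_k)=o(s_k^2). \tag{2.3}$$

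The part of $v_k$ on $\{|r_k|>s_k^{1/2}\}$ tends to zero in $L^q$, since the $q$-th power of its norm is at most $s_k^{(2-q)/2}$. The remaining part is bounded in $L^2$; let $v$ be its weak limit. The operator $G_0$ is bounded from $L^q$ to $L^p$ and compact on $L^2$, so $(G_0v_k,v_k)\to(G_0v,v)$.

Since $\int B_k\ge cs_k^2$, (2.3) shows that $v\ne0$. By weak lower semicontinuity it also gives
$$(Av,v)\le\tfrac2{n+1}\|f\|_2^2,\qquad\text{where } A=1-\tfrac n2G_0,\quad f=\langle\xi,v\rangle. \tag{2.4}$$
Moreover, $f$ is orthogonal to affine functions. The projection of $v$ to $\mathcal K$ is a real multiple of $\xi$, and $\int f=0$, so $v\perp\mathcal K$.

*Contradiction.* The operator $A$ is nonnegative with kernel $\mathcal K$, so (2.4) forces $f\neq0$. Let $\varphi=\Delta^{-1}f$, with $\Delta\ge0$, and put $\chi=(n-1)\varphi\xi+\nabla\varphi\cdot\xi$. The Killing equation gives $(D_0-\frac n2)\chi=f\xi$. Thus $Y=D_0\chi$ satisfies $AY=f\xi$.

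Since $f$ involves only eigenvalues of $\Delta$ that are at least $2(n+1)$,
$$(AY,Y)=\|f\|_2^2+\tfrac{n(n-1)}2\int f\varphi\le\Big(1+\tfrac{n(n-1)}{4(n+1)}\Big)\|f\|_2^2<\tfrac{n+1}2\|f\|_2^2.$$
Now $\|f\|_2^4=(AY,v)^2\le(AY,Y)(Av,v)$ contradicts (2.4). ∎

Let $\phi,\xi$ be as in Lemma 4, let $r=\phi-\xi$, and let $R:L^q\to L^p$ be bounded and symmetric. Apply Young's inequality to $(R\xi,r)$, separately on $\{|r|\le1\}$ and $\{|r|>1\}$. This gives
$$\tfrac2n\omega-((G_0+R)\phi,\phi)\ \ge\ c\,\mathcal N(r)-(Rr,r)-(R\xi,\xi)-C\int\big(|R\xi|^2+|R\xi|^p\big), \tag{2.5}$$
with $c,C>0$ depending only on $n$. The same splitting gives, for every measurable set $A\subset S^n$,
$$\|r\|_{L^q(A)}^2\le2\big(|A|^{1/n}+\mathcal N(r)^{1/n}\big)\mathcal N(r). \tag{2.6}$$
In particular, $\|r\|_q^2\le C\mathcal N(r)$.

For normalized $\phi$ we have $\Lambda^{-1}\|\phi\|_q^2=\frac2n\omega$. We will prove $(*)$ by showing that the right side of (2.5) is positive.

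## 3. Proof of Theorem 1

Let $n\ge3$ and $\Gamma=O(2)\times O(2)\times O(n-3)\subset O(n+1)$. We prove a more general statement.

**Proposition 5.** *For every $\kappa>0$ there is $t_0>0$ with the following property. Let $g$ be a smooth $\Gamma$-invariant metric on $S^n$ with $\|g-g_0\|_{C^{10}}\le t$, where $0<t\le t_0$. Assume that*

- *if $n\ge4$, the Weyl tensor satisfies $|W_g|\ge\kappa t$ everywhere;*
- *if $n=3$, the Cotton tensor has norm at least $\kappa t$ somewhere.*

*Then $g$ satisfies $(*)$. If $n\ge5$, so do all smooth metrics sufficiently $C^{10}$-close to $g$.*

In the proof, constants depend only on $n$ and $\kappa$, and $t$ is small. The symmetry is not used before Step 5.

For $z$ in the open unit ball of $\mathbb R^{n+1}$, put $\varepsilon=1-|z|$ and $P=z/|z|$. If $z=0$, let $P$ be any point of $S^n$. On $S^n$ define
$$\varrho(y)=|y+z|\in[\varepsilon,2],\qquad w=(\varepsilon/\varrho)^\beta,\qquad\mu=\int_{S^n}w^2,$$
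where $\beta=2$ for $n\ge4$ and $\beta=7/4$ for $n=3$. Then $\varrho\asymp\varepsilon+|y+P|$. Consequently,
$$\mu\asymp\varepsilon^4\ \ (n\ge5),\qquad \mu\ge c\varepsilon^4\ \ (n=4),\qquad\mu\asymp\varepsilon^3\ \ (n=3).$$
We write $k=O_j(f)$ if $|\nabla^ik|\le Cf\varrho^{-i}$ for $0\le i\le j$.

### Step 1. A gauge for each point and scale

Every metric $g$ on $S^n$ is conformal to $g_0(e^{k}\cdot,\cdot)$ for a unique trace-free symmetric endomorphism field $k=k[g]$. We apply three diffeomorphisms.

*(a) Normal coordinates.* Near $P$, consider $\exp_P^g\circ A_P\circ(\exp_P^{g_0})^{-1}$, where $A_P$ is the positive symmetric isometry from $(T_PS^n,g_0)$ to $(T_PS^n,g)$. Interpolate between this map and the identity, using fixed cutoff functions of $\operatorname{dist}(\cdot,P)$ and of $|z|$. The interpolation is a convex combination in $\mathbb R^{n+1}$ followed by radial projection.

We obtain diffeomorphisms $N_z$ that fix $P$, equal the identity for $|z|\le\frac14$, and equal the above map near $P$ for $|z|\ge\frac12$. By smooth dependence for ODEs, $N_z$ is $Ct$-close to the identity in $C^7$. The field $h_z=k[N_z^*g]$ satisfies $\|h_z\|_{C^6}\le Ct$. For $|z|\ge\frac12$, both $h_z$ and $\nabla h_z$ vanish at $P$.

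*(b) Dilation.* The Möbius map
$$m_z(y)=z+(1-|z|^2)\frac{y+z}{|y+z|^2}$$
has conformal factor $u=(1-|z|^2)\varrho^{-2}$. It satisfies $|m_z(y)-P|\le4\varepsilon/\varrho$ and $|\nabla^i\log u|\le C\varrho^{-i}$ for $i\geq1$. Conformal pullback preserves the pointwise norm of an endomorphism. So if $h=O(\operatorname{dist}(\cdot,P)^l)$ with $l\in\{2,3\}$, the chain rule gives
$$m_z^*h=O_6\big(\|h\|_{C^6}(\varepsilon/\varrho)^l\big). \tag{3.1}$$
For $|z|\le\frac12$ this holds without any vanishing assumption. In particular, $m_z^*h_z=O_6(tw)$ for all $z$.

*(c) The transverse-traceless gauge.* Let $\mathcal LX$ be the trace-free part of the Lie derivative $L_Xg_0$. The operator $\mathcal L^*\mathcal L$ is elliptic. For trace-free symmetric $k$, put
$$X(k)=-(\mathcal L^*\mathcal L)^{-1}\mathcal L^*k,\qquad\Pi k=k+\mathcal LX(k),$$
where the inverse is taken on the orthogonal complement of the kernel. Then $\operatorname{div}\Pi k=0$. For a fixed $\gamma$ with $1<\gamma<n-1$,
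$$k=O_6\big((\varepsilon/\varrho)^\gamma\big)\quad\Longrightarrow\quad X(k)=O_6\big(\varrho(\varepsilon/\varrho)^\gamma\big),\quad \Pi k=O_5\big((\varepsilon/\varrho)^\gamma\big). \tag{3.2}$$
Indeed, the Green kernel is $O(|y-y'|^{2-n})$, and
$$\int|y-y'|^{2-n}\varrho(y')^{-1-\gamma}\,dy'\le C\varrho(y)^{1-\gamma}.$$
This bounds $X(k)$. Interior elliptic estimates on balls of radius $\varrho/4$ bound its derivatives.

Take $X=X(m_z^*h_z)=O_6(tw\varrho)$ and $\Xi_z(y)=(y+X)/|y+X|$. This is a diffeomorphism $Ct$-close to the identity in $C^1$, and $\varrho\circ\Xi_z\asymp\varrho$. Set
$$F_z=N_z\circ m_z\circ\Xi_z,\qquad b=\exp\big(-\tfrac12k[F_z^*g]\big).$$
Then $\det b=1$, and $F_z^*g$ is conformal to $g_b=g_0(b^{-1}\cdot,b^{-1}\cdot)$.

On a ball of radius $\varrho/4$ rescaled to unit size, both $X$ and $m_z^*h_z$ have $C^6$-norm $O(tw)$. Taylor expansion on these balls gives
$$b=1-\tfrac12\Pi m_z^*h_z+O_4(t^2w^2). \tag{3.3}$$
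Hence
$$b-1=O_4(tw),\qquad|\operatorname{div}b|+|\Theta_b|\le Ct^2w^2/\varrho. \tag{3.4}$$

The construction is continuous in $z$. It is also equivariant: an element of $O(n+1)$ that fixes $z$ and preserves $g$ preserves $b$.

### Step 2. Choosing the gauge for a given spinor

Let $\phi\in L^q(S^n,g)$ with $\|\phi\|_q^q=\omega$. Consider the continuous map
$$z\longmapsto\int_{S^n}F_z^{-1}(x)\,|\phi(x)|^q\,dv_g(x)\in\mathbb R^{n+1}.$$
By Step 1, $|F_z^{-1}(x)+z|\le C\varepsilon/|x-P|$. Dominated convergence shows that the map extends continuously to the closed ball, with boundary values $-\omega z$. It therefore has a zero $z$ in the open ball.

Fix this $z$, pull $\phi$ back by $F_z$, and pass conformally to $g_b$. The resulting spinor is normalized and balanced. It remains to prove, for every $z$, that $G_b=D_b^{-1}$ exists and that
$$(G_b\phi,\phi)<\tfrac2n\omega\quad\text{for all normalized balanced }\phi. \tag{3.5}$$

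### Step 3. The positive term

Let $\vartheta=\frac12(\operatorname{tr}b-n)$. Since $\det b=1$ and $b$ is close to $1$, we have $\vartheta\asymp|b-1|^2$. We claim that
$$\int\vartheta\ge c\,t^2\mu. \tag{3.6}$$

Suppose $n\ge4$. Conformal invariance of the $(1,3)$ Weyl tensor gives
$$|W_{g_b}|\ge c\,u^2\kappa t\ge c\,tw\varrho^{-2}.$$
By (3.4) and the formula for curvature, it follows that $\sum_{i\le2}\varrho^i|\nabla^i(b-1)|\ge ctw$ at every point $y$.

Rescale the ball $B=B(y,\varrho(y)/4)$ to unit size. There $(b-1)/(tw(y))$ has $C^3$-norm at most $C$ and $C^2$-norm at least $c$. By interpolation, its $L^2$-norm is bounded below. Thus $\int_B|b-1|^2\ge ct^2\int_Bw^2$. Summing over a cover by such balls with bounded overlap gives (3.6).

Suppose $n=3$. The gradient of the Cotton tensor of $g$ is $O(t)$. So the Cotton tensor has norm at least $\kappa t/2$ at some point $x$ with $|x-P|\ge c$. At $y=F_z^{-1}(x)$ we have $\varrho\asymp\varepsilon$ and $w\asymp1$. By conformal invariance, the Cotton tensor of $g_b$ has norm at least $ct\varrho^{-3}$ there. The same argument on this single ball, with one more derivative, gives $\int|b-1|^2\ge ct^2\varepsilon^3$. This proves (3.6).

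### Step 4. The Green operator

By (3.4), $\|b-1\|_\infty+\|\nabla b\|_n\le Ct$. By (2.1) and the Sobolev inequality, $D_b-D_0:W^{1,a}\to L^a$ has norm $O(t)$ for $a=q$ and for $a=2n/(n+2)$. A Neumann series shows that $D_b$ is invertible and that, with $R=G_b-G_0$,
$$\|R\|_{L^q\to L^p}\le Ct,\qquad\|G_b\|_{L^q\to L^p}+\|G_b\|_{L^{2n/(n+2)}\to L^2}\le C. \tag{3.7}$$

Let $\xi\in\mathcal K_1$. The Killing equation gives $\sum_ie_i\cdot\nabla_{be_i}\xi=\frac12(\operatorname{tr}b)\xi$. So, with $S=\frac12\operatorname{div}b+\Theta_b$,
$$E:=(D_b-\tfrac n2)\xi=\vartheta\xi+S\xi,\qquad|E|\le Ct^2w^2/\varrho.$$
From $G_b\xi=\frac2n(\xi-G_bE)$ we obtain the exact identities
$$R\xi=-\tfrac2nG_bE,\qquad-(R\xi,\xi)=\tfrac4{n^2}\Big[\int\vartheta+(\Theta_b\xi,\xi)-(G_bE,E)\Big]. \tag{3.8}$$

### Step 5. The four-form vanishes

For a three-form $\Theta$ on $S^n$, put
$$\Omega(\Theta)=\int_{S^n}y\wedge\Theta(y)\,dv\in\textstyle\bigwedge^4\mathbb R^{n+1}.$$
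Killing spinors are restrictions of constant spinors on $\mathbb R^{n+1}$, and a tangent vector $X$ at $y$ acts as the ambient Clifford product $\pm Xy$ (see [B2]). Thus $\Theta$ acts as $\pm y\wedge\Theta$, and
$$|(\Theta\xi,\xi)|\le C|\Omega(\Theta)|\qquad\text{for all }\xi\in\mathcal K_1. \tag{3.9}$$

Choose orthonormal vectors $v_1,\dots,v_{n-2}$ perpendicular to $P$, each lying in one factor of $\mathbb R^2\times\mathbb R^2\times\mathbb R^{n-3}$. The reflections $\sigma_i$ in $v_i^\perp$ belong to $\Gamma$ and fix $z$. They therefore preserve $b$ and $\Omega(\Theta_b)$.

Complete the $v_i$ to an orthonormal basis of $\mathbb R^{n+1}$ by adding three vectors. Every basis four-vector contains some $v_i$, and so changes sign under $\sigma_i$. Hence
$$\Omega(\Theta_b)=0,\qquad(\Theta_b\xi,\xi)=0. \tag{3.10}$$

### Step 6. The remaining terms

We claim that
$$|(G_bE,E)|+\|G_bE\|_2^2+\|G_bE\|_p^p\le Ct^4\mu. \tag{3.11}$$
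For $n\ge5$ we have $\|E\|_q\le Ct^2\varepsilon^4\|\varrho^{-5}\|_q\le Ct^2\varepsilon^2$, and (3.11) follows from (3.7).

Let $n\in\{3,4\}$. Then $2\beta\ge n$, so $\|w^2\varrho^{-j}\|_a\le C\varepsilon^{n/a-j}$ for fixed $a>1$ and $j\ge0$. Thus
$$\|E\|_q\le Ct^2\varepsilon^{(n-1)/2},\qquad\|E\|_{2n/(n+2)}\le Ct^2\varepsilon^{n/2}.$$
By (3.7), the last two terms in (3.11) are at most $Ct^4\varepsilon^n$. The first term needs a cancellation.

Use stereographic coordinates $x\in\mathbb R^n$ with origin at $-P$, and the associated trivialization of spinors. Then $\xi=(1+|x|^2)^{-1/2}(1-x\cdot)\xi_0$ for a constant unit spinor $\xi_0$. Put $\xi^\circ=(1+|x|^2)^{-1/2}\xi_0$. Since $|\xi-\xi^\circ|\le C\varrho$, we have
$$\|E-S\xi^\circ\|_q\le Ct^2\|w^2\|_q\le Ct^2\varepsilon^{(n+1)/2}.$$
Therefore
$$(G_bE,E)=(G_bS\xi^\circ,S\xi^\circ)+O(t^4\varepsilon^n).$$

Write the first term on the right as $\langle\mathcal M\xi_0,\xi_0\rangle$, with $\mathcal M$ Hermitian. In dimensions 3 and 4 the spinor module is $\mathbb H$ or $\mathbb H^2$, and the real Clifford algebra acts as the algebra of all quaternion-linear maps. Both $D_b$ and $S$ are quaternion-linear, so $\mathcal M$ is too. If $n=3$, it follows that $\mathcal M$ is a real scalar, that is, a multiple of $e_1e_2e_3$. If $n=4$, then $\mathcal M$ also reverses chirality, because $G_b$ and $S$ do. In both cases $\mathcal M$ is Clifford multiplication by a real three-form.

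The unitary map $\psi(x)\mapsto v_i\cdot\psi(\sigma_ix)$ anticommutes with $D_b$ and $S$. It acts on $\xi^\circ$ by $\xi_0\mapsto v_i\cdot\xi_0$. So $\mathcal M$ anticommutes with every $v_i$. A three-form anticommutes with $v_i$ only if its contraction with $v_i$ is zero. The orthogonal complement of the $v_i$ in $\mathbb R^n$ has dimension two, so $\mathcal M=0$. This proves (3.11).

By (2.6) and (3.7), $|(Rr,r)|\le Ct\mathcal N(r)$. Inserting (3.6), (3.8), (3.10) and (3.11) in (2.5), we get
$$\tfrac2n\omega-(G_b\phi,\phi)\ge(c-Ct)\mathcal N(r)+(ct^2-Ct^4)\mu>0. \tag{3.12}$$
This proves (3.5), so $g$ satisfies $(*)$.

### Step 7. Openness for $n\ge5$

Let $g'$ be a metric, not assumed symmetric, and mark its data by primes. Take $g'$ so close to $g$ in $C^{10}$ that
$$\|g'-g_0\|_{C^{10}}\le2t,\qquad|W_{g'}|\ge\kappa t/2,\qquad\sup_z\|h_z'-h_z\|_{C^6}\le t^2.$$
The last condition can be met because the parameters in Step 1(a) range over a compact set.

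For $n\ge5$, symmetry was used only in (3.10). By (3.9), it suffices to show that $|\Omega(\Theta_{b'})|\le Ct^3\varepsilon^4$. Then (3.12) holds for $g'$ with $Ct^3$ in place of $Ct^4$.

By (2.1) and (3.3),
$$\Theta_b=\Theta_2(h_z,h_z)+O_0(t^3w^3/\varrho),$$
where $\Theta_2(h,\tilde h)$ is a fixed $O(n)$-equivariant bilinear contraction of $\Pi m_z^*h$ with $\nabla\Pi m_z^*\tilde h$. The same holds for $b'$. For $n\ge5$,
$$\int w^3/\varrho\le\int\varepsilon^5\varrho^{-6}\le C\varepsilon^4.$$
Since $\Omega(\Theta_b)=0$, it is now enough to prove
$$|\Omega(\Theta_2(h,\tilde h))|\le C\varepsilon^4\|h\|_{C^6}\|\tilde h\|_{C^6}. \tag{3.13}$$
This is immediate for $|z|\le\frac12$. For $|z|\geq\frac12$ we need it only when $h,\tilde h=O(\operatorname{dist}(\cdot,P)^2)$. We may take both norms equal to one.

Let $\iota(y)=2\langle y,P\rangle P-y$. This isometry commutes with $m_z$ and $\Pi$. Split $h$ and $\tilde h$ into even and odd parts under $\iota$. The odd parts are $O(\operatorname{dist}(\cdot,P)^3)$. Apply (3.1) and (3.2) with $\gamma=3<n-1$. Every term containing an odd part is then $O(\varepsilon^5\varrho^{-6})$, and contributes $O(\varepsilon^4)$ to (3.13).

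The even–even term $\Theta$ is $\iota$-invariant and is $O(w^2/\varrho)$. Since $\iota_*(P\wedge\Theta)=-P\wedge\Theta$ pointwise,
$$\Omega(\Theta)=\tfrac12\int(1+\iota_*)\big((y+P)\wedge\Theta\big).$$
As $|y+P|\le2\varrho$, this is $O(\int w^2)=O(\varepsilon^4)$. This proves (3.13) and Proposition 5. ∎

### Step 8. The ellipsoids

Parametrize $\mathcal E_s$ by $y\mapsto(1+sQ(y))^{-1/2}y$. The induced metric is $(1+sQ)^{-1}g_s$, where
$$g_s=g_0+\frac{s^2\,dQ\otimes dQ}{4(1+sQ)^2}.$$
The metric $g_s$ is $\Gamma$-invariant, and $\|g_s-g_0\|_{C^{10}}\le Cs^2$. We check the curvature hypothesis of Proposition 5 with $t=Cs^2$.

Let $n\ge4$, and regard $Q$ as a symmetric matrix. The principal curvatures at $x$ are $k_i=(1+s\nu_i)/|x+sQx|$, where $\nu_1\ge\dots\ge\nu_n$ are the eigenvalues of the form $Q$ on the tangent hyperplane. Interlacing gives $\nu_1=1$, $\nu_2\ge0\ge\nu_{n-1}$ and $\nu_n=-1$. By the Gauss equation, the sectional curvatures satisfy
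$$K_{1,2}+K_{n-1,n}-K_{1,n}-K_{2,n-1}=(k_1-k_{n-1})(k_2-k_n)\ge cs^2.$$
The Schouten tensor cancels from the left side. Hence $|W|\ge cs^2$ everywhere.

Let $n=3$. In Hopf coordinates,
$$g_s=f^{-1}d\theta^2+\cos^2\theta\,d\varphi_1^2+\sin^2\theta\,d\varphi_2^2,\qquad f(\theta)=1-s^2\sin^22\theta+O(s^3).$$
Label the three coordinate directions $0,1,2$. The curvature operator is diagonal, with
$$K_{01}=f+\tfrac12f'\tan\theta,\qquad K_{02}=f-\tfrac12f'\cot\theta,\qquad K_{12}=f.$$
The eigenvalues $A_i$ of the Schouten tensor satisfy $A_1=\frac f2+\frac{f'}{2\sin2\theta}$ and $A_1-A_0=\frac12f'\cot\theta$. So one component of the Cotton tensor is
$$\sqrt f\,\big(A_1'-(A_1-A_0)\tan\theta\big)=\sqrt f\,\Big(\frac{f'}{2\sin2\theta}\Big)'.$$
At $\theta=\pi/4$ this equals $4s^2+O(s^3)$.

In both cases Proposition 5 applies, with $\kappa$ independent of $s$. This proves Theorem 1. ∎

## 4. Proof of Theorem 2

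Put $\alpha=(n-1)/2$. Identify the cylinder $\mathbb R\times S^{n-1}$ conformally with $\mathbb R^n\setminus\{0\}$ by $x=e^\tau\theta$, and hence with the twice-punctured sphere. We use the cylinder metric and the Euclidean trivialization of spinors. Let $\mathsf T$ be the shift $\mathsf T\phi(\tau,\theta)=\phi(\tau+T,\theta)$. Spinors on $M_T$ are the functions with $\mathsf T\phi=-\phi$.

On the cylinder, $G_0$ commutes with translations, and its kernel has norm
$$c\,\big(\cosh(\tau-\tau')-\langle\theta,\theta'\rangle\big)^{-\alpha}. \tag{4.1}$$
Because of the exponential decay, $G_0$ acts on antiperiodic spinors and inverts $D$ on $M_T$.

Let $F_s=\{|\tau-s|<T/2\}$ and $\phi_s=1_{F_s}\phi$. Then
$$(D^{-1}\phi,\phi)_{M_T}=((G_0+R_s)\phi_s,\phi_s),\qquad R_s=1_{F_s}\sum_{j\ne0}(-1)^j\mathsf T^jG_01_{F_s}.$$
By (4.1) and the boundedness of $G_0$, the following bounds hold in the $L^q\to L^p$ norm, for large $T$ and $L\ge1$:
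$$\|R_s\|\le C,\qquad\|R_s1_{\{|\tau-s|\le T/2-L\}}\|\le CTe^{-L/2}. \tag{4.2}$$

The Möbius images in $L^q$ of elements of $\mathcal K_1$ are the *bubbles* $\Phi=uU$, where
$$\rho^2=\varepsilon^2+|x-a|^2,\qquad u=\frac{2\varepsilon|x|}{\rho^2},\qquad U=u^\alpha\,\frac{(\varepsilon+(a-x)\cdot)\xi_0}{\rho}.$$
Here $a\in\mathbb R^n$, $\varepsilon>0$ and $|\xi_0|=1$. We have $G_0\Phi=\frac2nU$. The round metric in which $\Phi$ is a unit Killing spinor is $u^2$ times the cylinder metric.

A translation in $\tau$ makes any bubble *centred*, meaning $|a|^2+\varepsilon^2=1$. For a centred bubble,
$$\rho\ge\big||x|-1\big|,\qquad u\le C\varepsilon e^{-|\tau|}\ \text{ for }|\tau|\ge1,\qquad\int_{|\tau|\le1}(|U|+|\Phi|)\le C\varepsilon^\alpha. \tag{4.3}$$

### Step 1. Reduction to a centred bubble

Suppose that, along a sequence $T\to\infty$, there are spinors $\phi$ on $M_T$ with $\|\phi\|_q^q=\omega$ and $(D^{-1}\phi,\phi)\ge\frac2n\omega$.

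By averaging, choose $s$ so that $|\phi|^q$ has mass $O(T^{-1/2})$ within distance $\sqrt T$ of $\partial F_s$. By (4.2), $(R_s\phi_s,\phi_s)\to0$, and so $\delta(\phi_s)\to0$. Balancing $\phi_s$ and applying Lemma 4 gives a bubble $\Phi'$ with $\|\phi_s-\Phi'\|_q\to0$. Translate so that $\Phi'$ is centred.

By (4.3), $|\phi|^q$ has mass $\omega-o(1)$ in $F_s\cap F_0$. Hence $\|\phi_0-\Phi'\|_q\to0$ and $\delta(\phi_0)\to0$. Now balance $\phi_0$ and apply Lemma 4 again. We obtain $\phi_0=\Phi+r$, with $\Phi$ a bubble. In the round metric belonging to $\Phi$, inequality (2.5) holds and $\mathcal N(r)\to0$.

Since $\|\Phi-\Phi'\|_q\to0$, (4.3) shows that a bounded translation centres $\Phi$. After this translation, the fundamental domain is $F=F_s$ with $|s|\le C$. Write $R=R_s$.

The set $A=\{|\tau|>T/4\}$ has round measure $o(1)$. By (4.2) and (2.6),
$$|(Rr,r)|\le C\|r\|_{L^q(A)}^2+o(1)\|r\|_q^2=o(\mathcal N(r)).$$
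Put $\eta=\varepsilon e^{-T/2}$. We will prove, uniformly over centred bubbles, that
$$\int\big(u|R\Phi|^2+|R\Phi|^p\big)\le CT\eta^n, \tag{4.4}$$
$$-(R\Phi,\Phi)\ge(ce^{T/2}-CT)\,\eta^n. \tag{4.5}$$
The integral in (4.4) is the last integral of (2.5), written in the cylinder metric. So these estimates make the right side of (2.5) positive for large $T$. This contradicts the choice of $\phi$.

### Step 2. Proof of (4.4)

On $F$ we have $R\Phi=\frac2nH-Z$, where
$$H=\sum_{j\ne0}(-1)^j\mathsf T^jU,\qquad Z=\sum_{j\ne0}(-1)^j\mathsf T^jG_0(1_{F^c}\Phi).$$
By (4.1) and (4.3),
$$|G_0(1_{F^c}\Phi)|\le C\eta^{\alpha+1}e^{-\alpha\left||\tau|-T/2\right|}.$$
Put $d=T/2-|\tau|$, so that $d\ge-C$ on $F$. Summing geometric series gives, on $F$,
$$|H|\le C\eta^\alpha e^{-\alpha d},\qquad|DH|+|Z|\le C\eta^{\alpha+1}e^{-\alpha d}. \tag{4.6}$$
Since $\alpha p=2\alpha+1=n$, we get $\int|R\Phi|^p\le C\eta^n$. For $|\tau|\ge1$ we have $u\le C\eta e^d$, so $\int_{|\tau|\ge1}u|R\Phi|^2\le CT\eta^n$.

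On $\{|\tau|\le1\}$ we pair the terms $j$ and $-j$ of $H$. For $\ell=e^{-jT}$ with $j\ge1$,
$$U(\ell x)+U(x/\ell)=(2\varepsilon\ell|x|)^\alpha\left[\frac{\varepsilon+a-\ell x}{(1-2\ell\langle a,x\rangle+\ell^2|x|^2)^{n/2}}+\frac{\ell\varepsilon+\ell a-x}{(\ell^2-2\ell\langle a,x\rangle+|x|^2)^{n/2}}\right]\cdot\xi_0.$$
The bracket has bounded gradient. On $|x|=1$ it is a bounded multiple of $\varepsilon+a-x$. By (4.3), it is therefore $O(\rho)$.

Using (4.6) for $Z$, together with $\eta\le\rho$, we conclude that $|R\Phi|\le C\varepsilon^\alpha e^{-\alpha T}\rho$ on $\{|\tau|\le1\}$. Hence
$$\int_{|\tau|\le1}u|R\Phi|^2\le C\varepsilon^ne^{-(n-1)T}\le C\eta^n.$$
This proves (4.4).

### Step 3. Proof of (4.5)

By (4.3) and (4.6), $\int_F(|U||DH|+|\Phi||Z|)\le CT\eta^n$. Since $\Phi=\frac2nDU$, integration by parts gives
$$(R\Phi,\Phi)=\frac4{n^2}\int_{\partial F}\langle\nu\cdot U,H\rangle+O(T\eta^n),$$
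where the outer normal $\nu$ acts as $\pm\theta$.

The vectors $\theta$, $a-x$ and $a-\ell x$ are coplanar, so their Clifford product is a vector. It follows that, for every $\ell>0$,
$$\big\langle\theta\cdot(\varepsilon+a-x)\cdot\xi_0,\ (\varepsilon+a-\ell x)\cdot\xi_0\big\rangle=\varepsilon(1-\ell)|x|.$$
Therefore
$$\langle\theta\cdot U(x),U(\ell x)\rangle=2^{n-1}\varepsilon^n\,\frac{\ell^\alpha(1-\ell)|x|^n}{\rho(x)^n\rho(\ell x)^n}.$$

Uniformly over centred bubbles, $\rho(x)\sim1$ as $x\to0$ and $\rho(x)\sim|x|$ as $x\to\infty$. Take $\ell=e^{jT}$. The boundary component $|x|\asymp e^{T/2}$ dominates for $j<0$, and the component $|x|\asymp e^{-T/2}$ dominates for $j>0$. In both cases, uniformly in $j\neq0$,
$$\int_{\partial F}\langle\nu\cdot U,\mathsf T^jU\rangle=\big(2^{n-1}|S^{n-1}|+o(1)\big)\,\varepsilon^ne^{-\alpha|j|T}.$$
Summing with the signs $(-1)^j$ gives
$$\int_{\partial F}\langle\nu\cdot U,H\rangle=-\big(2^n|S^{n-1}|+o(1)\big)\,e^{T/2}\eta^n.$$
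This proves (4.5) and Theorem 2. ∎

## 5. Proof of Theorem 3

We use Ammann's characterization [A2]: $\lambda^\pm_{\min}$ is the infimum of $\|D\psi\|_q^2/|(D\psi,\psi)|$ over smooth $\psi$ with $\pm(D\psi,\psi)>0$. For fixed $\psi$, this quotient is continuous in $g\in C^1$. This proves openness.

For density, we extend the mass argument of [AHM] to metrics that need not be conformally flat anywhere. We then perturb the mass.

### Step 1. A nonzero mass gives the strict inequality

Let $G=D^{-1}$, let $\alpha=(n-1)/2$, and fix $P\in M$. Take normal coordinates at $P$, and change $g$ conformally so that $\det g=1$ near $P$ in these coordinates. There $D$ has the form (2.1) with flat background and $b=1+O(|x|^2)$. Thus $\operatorname{tr}b-n=O(|x|^4)$ and $\Theta_b=O(|x|^3)$.

Let $0\le\zeta\le1$ be a cutoff supported in a small coordinate ball and equal to $1$ near $P$. Fix a unit spinor $\xi_0$. If $n=4$, take both chiral parts of $\xi_0$ nonzero. Put
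$$u=\frac{2\varepsilon}{\varepsilon^2+|x|^2},\qquad U_\pm=\frac{(2\varepsilon)^\alpha(\varepsilon\mp x\cdot)\xi_0}{(\varepsilon^2+|x|^2)^{n/2}},\qquad U_0=-\frac{2^\alpha x\cdot\xi_0}{|x|^n},$$
$$\phi_\pm=\pm\tfrac n2\zeta uU_\pm,\qquad E_\pm=D(\zeta U_\pm)-\phi_\pm.$$

We have $|E_\pm|\le C\varepsilon^\alpha|x|^{2-n}$, and $|x|^{2-n}\in L^q_{\rm loc}$ because $n<5$. So $\varepsilon^{-\alpha}E_\pm\to\pm E_0$ in $L^q$ as $\varepsilon\to0$, where $E_0=D(\zeta U_0)$ on $M\setminus\{P\}$.

From $G\phi_\pm=\zeta U_\pm-GE_\pm$ and (2.1),
$$(G\phi_\pm,\phi_\pm)=\pm\tfrac n2\int\zeta^2u^n-(E_\pm,\zeta U_\pm)+(GE_\pm,E_\pm),$$
$$\langle E_\pm,\zeta U_\pm\rangle=\zeta^2\big[\pm\tfrac12(\operatorname{tr}b-n)u^n+\langle\Theta_bU_\pm,U_\pm\rangle\big].$$
Here $\int\zeta^2u^n=\omega+O(\varepsilon^n)$, and the trace term integrates to $O(\varepsilon^n|\log\varepsilon|)$. The term containing $\Theta_b$ is bounded by $C\varepsilon^{n-1}|x|^{5-2n}$, which is integrable for $n<5$. By dominated convergence,
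$$(G\phi_\pm,\phi_\pm)=\pm\tfrac n2\omega+\varepsilon^{n-1}\mathsf m+o(\varepsilon^{n-1}),\qquad\mathsf m=(GE_0,E_0)-\int\zeta^2\langle\Theta_bU_0,U_0\rangle.$$
Also $\|\phi_\pm\|_q^2\le\frac n2\omega\Lambda$. So if $\mathsf m\ne0$, one of the two signs gives $\lambda_{\min}<\Lambda$.

### Step 2. Making the mass nonzero

Let $\Psi=GE_0\in L^p$. The spinor $\Psi-\zeta U_0$ is harmonic on $M\setminus\{P\}$. It is not identically zero, because $\zeta U_0\notin L^p$. For $n=4$ the same holds for each chiral part. By unique continuation, there is a point $P'\notin\operatorname{supp}\zeta$ at which $\Psi$ is nonzero, with both chiral parts nonzero if $n=4$.

There is then an orthonormal frame at $P'$ with $\langle e_1e_2e_3\Psi,\Psi\rangle\ne0$. For $n=3$ this holds because $e_1e_2e_3=\pm1$. For $n=4$, the three-form dual to a vector $v$ gives the value $\pm2\langle v\cdot\Psi^+,\Psi^-\rangle$, and $v\mapsto v\cdot\Psi^+$ maps onto the negative half-spinor space.

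Extend the frame near $P'$ so that $e_3=\nabla f/|\nabla f|$ for some function $f$. Let $\chi\not\equiv0$ be a cutoff near $P'$, with support disjoint from that of $\zeta$, and so small that $\langle e_1e_2e_3\Psi,\Psi\rangle$ has one sign on it. For large $L$, put
$$k=\chi\big[\cos(Lf)(e_1\otimes e_1-e_2\otimes e_2)+\sin(Lf)(e_1\otimes e_2+e_2\otimes e_1)\big].$$
Apply (2.1) with background $g$ and $b=e^{tk}$. The Dirac operator of the new metric is $D+tA_1+t^2A_2+O(t^3)$.

Since $k(\nabla f)=0$, the field $\operatorname{div}k$ is bounded independently of $L$, and hence so is $A_1\Psi$. The three-form in $A_2$ is
$$-\frac14\sum_{i,j,l\text{ distinct}}g\big(k(\nabla_{e_i}k)e_j,e_l\big)e_ie_je_l=\tfrac12L\chi^2|\nabla f|\,e_1e_2e_3+O(1).$$

The perturbation changes only $G$ in the formula for $\mathsf m$. By the resolvent expansion, the coefficient of $t^2$ in $\mathsf m(t)$ is
$$(GA_1\Psi,A_1\Psi)-(A_2\Psi,\Psi)=-\frac L2\int\chi^2|\nabla f|\,\langle e_1e_2e_3\Psi,\Psi\rangle+O(1).$$
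Fix $L$ so large that this is nonzero. Then $\mathsf m(t)\ne0$ for all small $t\ne0$, so these metrics have $\lambda_{\min}<\Lambda$. They converge smoothly to $g$ as $t\to0$. Undoing the initial conformal change proves density. ∎

## References

[A1] B. Ammann, *A spin-conformal lower bound of the first positive Dirac eigenvalue*, Differential Geom. Appl. 18 (2003).

[A2] B. Ammann, *The smallest Dirac eigenvalue in a spin-conformal class and cmc immersions*, Comm. Anal. Geom. 17 (2009); *A variational problem in conformal spin geometry*, Habilitationsschrift, Hamburg, 2003.

[ADHH] B. Ammann, M. Dahl, A. Hermann, E. Humbert, *Mass endomorphism, surgery and perturbations*, Ann. Inst. Fourier 64 (2014).

[AGHM] B. Ammann, J.-F. Grosjean, E. Humbert, B. Morel, *A spinorial analogue of Aubin's inequality*, Math. Z. 260 (2008).

[AHM] B. Ammann, E. Humbert, B. Morel, *Mass endomorphism and spinorial Yamabe type problems on conformally flat manifolds*, Comm. Anal. Geom. 14 (2006).

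[B1] C. Bär, *Lower eigenvalue estimates for Dirac operators*, Math. Ann. 293 (1992).

[B2] C. Bär, *Real Killing spinors and holonomy*, Comm. Math. Phys. 154 (1993).

[BG] J.-P. Bourguignon, P. Gauduchon, *Spineurs, opérateurs de Dirac et variations de métriques*, Comm. Math. Phys. 144 (1992).

[BMW] W. Borrelli, A. Malchiodi, R. Wu, *Ground state Dirac bubbles and Killing spinors*, Comm. Math. Phys. 383 (2021).

[Br] S. Brendle, *Convergence of the Yamabe flow in dimension 6 and higher*, Invent. Math. 170 (2007).

[FZ] A. Figalli, Y. R.-Y. Zhang, *Sharp gradient stability for the Sobolev inequality*, Duke Math. J. 171 (2022).

[GL] W. Gong, G. Lu, *Existence results for coupled Dirac systems via Rabinowitz-Floer theory*, arXiv:1511.06829.

[H] O. Hijazi, *A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors*, Comm. Math. Phys. 104 (1986).

[I1] T. Isobe, *Nonlinear Dirac equations with critical nonlinearities on compact spin manifolds*, J. Funct. Anal. 260 (2011).

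[I2] T. Isobe, *A perturbation method for spinorial Yamabe type equations on $S^m$ and its application*, Math. Ann. 355 (2013).

[IX] T. Isobe, T. Xu, *Solutions of spinorial Yamabe-type problems on $S^m$: perturbations and applications*, arXiv:2304.02807.

[L] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The limit case, Part 1*, Rev. Mat. Iberoamericana 1 (1985).

[M] S. Maier, *Generic metrics and connections on Spin- and Spin$^c$-manifolds*, Comm. Math. Phys. 188 (1997).

[SX] Y. Sire, T. Xu, *On the Bär-Hijazi-Lott invariant for the Dirac operator and a spinorial proof of the Yamabe problem*, arXiv:2112.03640.

[WX] J. Wei, T. Xu, *Noncompactness and a sharp dimension threshold for the spinorial Yamabe equation*, arXiv:2611.38828.

[WZ] G. Wang, M. Zhang, *Stability of spinorial Sobolev inequalities on $\mathbb S^n$*, arXiv:2508.09047.
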